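\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Nb}{\overline{\mathbb{N}}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Op}{\mathfrak{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\En}{\mathcal{E}_n}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}

\title{\bf On the hydrodynamic limit of condensing zero-range processes
with local and nonlocal jumps}
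\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the hydrodynamic limit of symmetric zero-range processes whose jump
rates have a positive finite limit. The rates need not be monotone, and the
initial profile may exceed the critical density of condensation. The limit
equation is
\[
\partial_tu-\Op[\varphi(u)]=0,
\]
where $\Op$ is a local or nonlocal symmetric L\'evy operator and $\varphi$ is
constant above the critical density. For diffusive jumps we also show that
initial macroscopic condensates act as reservoirs in one dimension and are
frozen in higher dimensions. The main step holds for arbitrary initial
configurations of bounded mass: in a norm defined by the resolvent of the
random walk, the process stays close to a monotone numerical scheme for the
limit equation. A Liouville type theorem for the particle system provides the
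required sign, and no two-blocks estimate is used.

\medskip
\noindent\textbf{R\'esum\'e.} Nous \'etablissons la limite hydrodynamique des
processus de port\'ee nulle sym\'etriques avec condensation, y compris
au-del\`a de la densit\'e critique. La preuve compare le processus \`a un
sch\'ema num\'erique monotone dans une norme d\'efinie par la r\'esolvante.

\medskip
\noindent\textit{Keywords:} zero-range process, condensation, hydrodynamic
limit, Stefan problem, resolvent, local and nonlocal operators.
\textit{MSC:} 60K35, 82C22, 35K65, 35R11.
\end{abstract}

\noindent\textbf{Version fran\c{c}aise abr\'eg\'ee}

Le processus \eqref{eq:gen} n'a pas d'\'equilibre produit de densit\'e
sup\'erieure \`a $\rho_c$. Le Th\'eor\`eme \ref{thm:main} montre que sa
densit\'e suit n\'eanmoins l'\'equation \eqref{eq:PDE}, et d\'ecrit le devenir
des condensats initiaux. Il d\'ecoule du Th\'eor\`eme \ref{thm:comp}, qui
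transpose au syst\`eme de particules la m\'ethode d'unicit\'e de
\cite{BrCr79,DTEnJa17}.

\section{Introduction}

We consider the zero-range process \cite{Spi70} on the grid $\Omega_n$ of mesh
$1/n$ in $\Omega=\R^d$ or $\Omega=\R^d/\Zd$. This is the Markov process
$\eta^n_t$ whose generator maps a function $\Theta$ to
\begin{equation}\label{eq:gen}
\theta_n\sum_{x\in\Omega_n}\sum_{z\in\Zd}p_n(z)\,g(\eta(x))
\big(\Theta(\eta-\one_x+\one_{x+z/n})-\Theta(\eta)\big).
\end{equation}
Here $\eta(x)\in\N=\{0,1,\dots\}$ is the number of particles at $x$, $g$ the
jump rate, $p_n$ a symmetric jump law, and $\theta_n$ the time scale. We
suppose that $g(k)\to\gamma\in(0,\infty)$ as $k\to\infty$. The product
equilibria have the marginals
\[
m_\lambda(k):=\frac1{Z(\lambda)}\frac{\lambda^k}{g(k)!},\qquad
g(k)!:=g(1)\cdots g(k),\qquad Z(\lambda):=\sum_{k\ge0}\frac{\lambda^k}{g(k)!}.
\]
As $\lambda\uparrow\gamma$, the mean $R(\lambda)$ of $m_\lambda$ increases to
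the critical density $\rho_c\in(0,\infty]$. The process is \emph{condensing}
if $\rho_c<\infty$. The standard example is $g(k)=1+b/k$ with $b>2$
\cite{Eva00}, for which the mass in excess of $\rho_c$ sits on a single site
in equilibrium \cite{GrScSp03,ArLo09}. If the underlying random walks converge
to a L\'evy process with generator $\Op$, the particle density is expected to
converge to the solution of
\begin{align}
\partial_tu-\Op[\varphi(u)]&=0&&\text{in}\quad Q_T:=\Omega\times(0,T),
\label{eq:PDE}\\
u(x,0)&=u_0(x)&&\text{on}\quad\Omega,\label{eq:IC}
\end{align}
where $\varphi:=R^{-1}$ on $[0,\rho_c)$ and $\varphi:=\gamma$ on
$[\rho_c,\infty)$. For a condensing process this is a problem of Stefan type.

To our knowledge, this convergence has remained open for profiles that exceed
$\rho_c$. The entropy method of \cite{GuPaVa88}, in the form given in
\cite[Chapter 5]{KiLa99}, uses exponential moments which are not available
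here. Coupling arguments, used for long jumps in \cite{Jar08}, need $g$ to be
nondecreasing, and then $\rho_c=\infty$. The closest results concern diffusive
jumps on the torus. Stamatakis \cite{Sta15} obtained the limit for smooth
subcritical profiles by the relative entropy method of \cite{Yau91}. For
general profiles, Loulakis and Stamatakis \cite{LoSt19} showed that limit
points solve \eqref{eq:PDE} in a generalized Young measure sense. They obtain
a closed equation for the density under the hypothesis that a two-blocks
estimate holds.

This note proves the convergence, together with local equilibrium, for all
integrable profiles, in all dimensions, and for short and long jumps. We also
treat initial condensates. For diffusive jumps in one dimension, every finite
measure is allowed as initial profile. In higher dimensions we show that the
closed equation is false without some restriction on the initial
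configurations.

The method comes from the uniqueness theory for \eqref{eq:PDE}. Following
Brezis and Crandall \cite{BrCr79}, del Teso, Endal and Jakobsen
\cite{DTEnJa17} measure the difference $\U$ of two solutions by
$\int\U\,(\veps I-\Op)^{-1}[\U]$ and let $\veps\to0^+$. Their argument
tolerates flat parts of $\varphi$, and it applies equally to discretizations
of $\Op$. We use it for the difference between the particle system and the
discretized equation. Related $H^{-1}$ norms are classical for other particle
systems \cite{ChYa92,FuSp97,KiLa99}. The new difficulty is that $g$ is not
monotone, while both objects being compared may carry macroscopic mass on a
vanishing fraction of the sites. We overcome it with a maximum principle for
stationary states in which some sites hold infinitely many particles.

\section{Main results}

Our hypotheses are as follows:
\begin{align}
&g(0)=0,\quad g(k)>0\text{ for }k\ge1,\quad\text{and}\quad
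g(k)\to\gamma\in(0,\infty)\text{ as }k\to\infty.
\tag{$\textup{A}_g$}\label{Ag}\\[2pt]
&\parbox[t]{0.85\textwidth}{$\theta_n\to\infty$, and the symmetric
probabilities $p_n$ on $\Zd\setminus\{0\}$ converge pointwise to a probability
$p$ whose support generates $\Zd$.}
\tag{$\textup{A}_p$}\label{Ap}\\[2pt]
&\parbox[t]{0.85\textwidth}{$\widehat L_n(\xi):=\theta_n\sum_zp_n(z)
(1-\cos(z\cdot\xi/n))\to\widehat\Op(\xi)$ for all $\xi\in\R^d$, where
$-\widehat\Op$ is the symbol of the generator $\Op$ of a symmetric L\'evy
process. Moreover, there are $c,s>0$ such that $\widehat L_n(\xi)\ge c|\xi|^s$
for all $\xi\in[-\pi n,\pi n]^d$ with $|\xi|\ge1$.}
\tag{$\textup{A}_\Op$}\label{AL}
\end{align}

Functions on $\Omega_n$ are extended to $\Omega$ as constants on the cells
$x+[0,1/n)^d$, so that the mass of a configuration is
$\|\eta\|_{L^1}=n^{-d}\sum_x\eta(x)$. We write $(f_1,f_2):=\int_\Omega f_1f_2
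\dd x$, $g^*:=\sup g$, and
\[
L_n[\psi]:=\theta_n\sum_zp_n(z)\big(\psi(\cdot+\tfrac zn)-\psi\big),\qquad
\En[\psi]:=-(\psi,L_n[\psi]),\qquad B^n_\veps:=(\veps I-L_n)^{-1}.
\]
The capacity of a finite set $A\subset\Omega_n$ is
$\capa_n(A):=\inf\{\|q\|_{L^1}:\ q\ge0,\ B_1^n[q]\ge1\text{ on }A\}$, where
$q$ is a function on $\Omega_n$.

Let $\Nb:=\N\cup\{\infty\}$ be the one-point compactification of $\N$, and set
$g(\infty):=\gamma$. A \emph{local function} is a continuous function on
$\Nb^{\Zd}$ that depends on finitely many coordinates. We put
$\tau_x\eta:=(\eta(x+z/n))_{z\in\Zd}$. If $Z(\gamma)=\infty$ we set
$m_\gamma:=\delta_\infty$. The mean $\bar f(\lambda)$ of a local function $f$
under $m_\lambda^{\otimes\Zd}$ is then continuous on $[0,\gamma]$.

\begin{definition}\label{def:sol}
(a) Let $0\le u_0\in L^1\cap L^\infty$. A solution of
\eqref{eq:PDE}--\eqref{eq:IC} is a function $0\le u\in
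L^\infty(0,T;L^1\cap L^\infty)$ such that
\[
(u(t),\psi)=(u_0,\psi)+\int_0^t(\varphi(u(s)),\Op[\psi])\dd s
\qquad\text{for all }\psi\in C_{\rm c}^\infty(\Omega),\ t\in[0,T].
\]
For $0\le u_0\in L^1$, the solution $u(t)$ is the $L^1$ limit of the solutions
with data $\min\{u_0,K\}$ as $K\to\infty$.

(b) Let $d=1$ and $\Op=a\partial_x^2$ with $a>0$. A \emph{measure solution} is
a pair $(\mu,\sigma)\in C([0,T];H^{-1})\times L^2(0,T;H^1)$ such that the
$\mu_t$ are nonnegative measures of bounded mass,
$\partial_t\mu=a\partial_x^2\sigma$ in $\mathcal D'(Q_T)$, and for a.e.\ $t$,
\begin{equation}\label{eq:graph}
\sigma(t)=\varphi(\mu_t^{\rm ac})\quad\text{a.e.}\qquad\text{and}\qquad
\sigma(t)=\gamma\quad\mu_t^{\rm s}\text{-a.e.}
\end{equation}
Here $\mu_t=\mu_t^{\rm ac}\dd x+\mu_t^{\rm s}$ is the Lebesgue decomposition,
and $\sigma(t)$ is taken continuous.

(c) The processes $\eta^n$ have the \emph{hydrodynamic limit} $(\mu,\sigma)$
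if, as $n\to\infty$,
\begin{align}
&\E\sup_{t\le T}\Big|(\eta^n_t,\psi)-\int_\Omega\psi\dd\mu_t\Big|\to0
&&\text{for all }\psi\in C_{\rm c}^\infty(\Omega),\label{eq:HL}\\
&\E\Big|\iint_{Q_T}\psi\,\big(f(\tau_x\eta^n_t)-\bar f(\sigma)\big)
\dd x\dd t\Big|\to0
&&\text{for all local }f\text{ and }\psi\in C_{\rm c}(\Omega\times[0,T]).
\label{eq:LE}
\end{align}
\end{definition}

On $\R^d$, existence and uniqueness in (a) are contained in \cite{DTEnJa17}.
Section \ref{sec:scheme} gives a short proof that also covers the torus.

\begin{remark}\label{rem:basic}
(a) From $g(k)m_\lambda(k)=\lambda m_\lambda(k-1)$ we get
\begin{equation}\label{eq:moments}
\sum_kg(k)m_\lambda(k)=\lambda\qquad\text{and}\qquad
\sum_kkg(k)m_\lambda(k)=\lambda(R(\lambda)+1).
\end{equation}
For $0<\lambda<\gamma$, the covariance of $k$ and $g(k)$ is thus $\lambda$.
The variance of $k$ is $\lambda R'(\lambda)$, and that of $g(k)$ is at most
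$g^*\lambda$. Hence $R'\ge1/g^*$, and $\varphi$ is $g^*$-Lipschitz. Note also
that $\varphi(R(\lambda))=\lambda$ whenever $\lambda\le\gamma$ and
$R(\lambda)<\infty$.

(b) By L\'evy's continuity theorem, the convergence in \eqref{AL} is locally
uniform. Since $\widehat L_n^{1/2}$ is subadditive, $\widehat L_n(\xi)\le
C(1+|\xi|^2)$. By Fourier inversion, $L_n[\psi]\to\Op[\psi]\in C_0(\Omega)$
uniformly for $\psi\in C_{\rm c}^\infty(\Omega)$. In particular $\En[\psi]$ is
bounded.

(c) Assumptions \eqref{Ap} and \eqref{AL} hold in the \emph{diffusive case},
where $\theta_n=n^2$ and $p_n=p$ is symmetric, generates $\Zd$, and has finite
variance. They hold for $\theta_n=n^\alpha$ and $p_n(z)=c|z|^{-d-\alpha}$ with
$\alpha\in(0,2)$, and then $\Op$ is a multiple of $-(-\Delta)^{\alpha/2}$.
Adding the rates $\theta_np_n$ of these examples gives operators with a local
and a nonlocal part.
\end{remark}

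\begin{theorem}[Hydrodynamic limit]\label{thm:main}
Assume \eqref{Ag}, \eqref{Ap}, and \eqref{AL}. Let $T>0$, and let $\eta_0^n$
be configurations with $\sup_n\|\eta_0^n\|_{L^1}<\infty$.

\noindent\textup{(a) (Integrable profiles)} If $\eta^n_0\to u_0$ weakly in
$L^1(\Omega)$, then $\eta^n$ has the hydrodynamic limit $(u\dd x,\varphi(u))$,
where $u$ is the solution of \eqref{eq:PDE}--\eqref{eq:IC}.

\noindent\textup{(b) (Frozen condensates)} Let $\eta_0^n=\bar\eta^n+\zeta^n$
be a sum of two configurations. Suppose that $\bar\eta^n\to u_0$ weakly in
$L^1(\Omega)$, that $\zeta^n\dd x$ converges vaguely to a measure $\zeta$, and
that $\capa_n(\supp\zeta^n)\to0$. Then $\eta^n$ has the hydrodynamic limit
$(u\dd x+\zeta,\varphi(u))$, with $u$ as in \textup{(a)}.

\noindent\textup{(c) (One dimension)} Consider the diffusive case with $d=1$,
and suppose that $\eta_0^n\dd x$ converges narrowly to a measure $\mu_0$. Then
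there is a unique measure solution $(\mu,\sigma)$ starting from $\mu_0$, and
it is the hydrodynamic limit of $\eta^n$.
\end{theorem}

\begin{remark}
(a) Take $f(\omega)=\omega_0\one_{\omega_0\le K}$ in \eqref{eq:LE} and let
$K\to\infty$. In part (a), the sites with bounded occupation carry the density
$\min\{u,\rho_c\}$. The excess $(u-\rho_c)^+$ lies on sites whose occupation
diverges.

(b) Part (a) extends, with convergence in probability, to random $\eta_0^n$
such that $\eta_0^n\dd x\to u_0\dd x$ narrowly in probability and
$\sup_n\E\|(\eta_0^n-K)^+\|_{L^1}\to0$ as $K\to\infty$. Indeed, along a
subsequence, Skorokhod's theorem lets us assume that $\eta^n_0\dd x$ and all
the numbers $\|(\eta_0^n-K)^+\|_{L^1}$, $K\in\N$, converge almost surely. By
Fatou's lemma the $\eta_0^n$ are then almost surely uniformly integrable, and
we condition on them.

(c) In the diffusive case, take $q=\one_A/B_1^n[\one_0](0)$ and use $\widehat
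L_n(\xi)\le C|\xi|^2$ in \eqref{eq:parseval} below. This gives
$\capa_n(A)\le Cn^{2-d}\,\#A$ for $d\ge3$, and $\capa_n(A)\le C\,\#A/\log n$
for $d=2$. So finitely many condensates are frozen when $d\ge2$. Moreover,
every finite measure $\zeta\ge0$ is a limit of configurations on $o(\log n)$
sites. By part (b) with $u_0=0$, even a smooth subcritical profile can
therefore stay constant in time. On the torus these initial states have
relative entropy $O(n^d)$, since $-\log m_\lambda(k)\le C(1+k)$ for
$0<\lambda<\gamma$. Hence \eqref{eq:PDE} does not follow from the usual
entropy bound alone when $d\ge2$.

(d) Outside the three cases above, for instance for $n^{d-2}$ piles of height
$n^2$ in dimension $d\ge3$, we do not identify the limit. Theorem
\ref{thm:comp} still applies and reduces the question to a deterministic one.
\end{remark}

\section{Comparison with a numerical scheme}

We compare the process with the solution $v^n$ of the semi-discrete scheme
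\begin{equation}\label{eq:scheme}
\partial_tv-L_n[\varphi(v)]=0\qquad\text{in}\quad Q_T
\end{equation}
that has the same initial value, $v^n(0)=\eta_0^n$. Assumption \eqref{AL} is
not needed in this section.

\begin{theorem}[Comparison]\label{thm:comp}
Assume \eqref{Ag} and \eqref{Ap}, and let $\eta_0^n$ be any configurations
with $\|\eta_0^n\|_{L^1}\le M$. Then, as $n\to\infty$,
\begin{equation}\label{eq:comp}
\sup_{t\le T}\E\big(\eta_t^n-v^n(t),B_1^n[\eta_t^n-v^n(t)]\big)\to0,
\end{equation}
and \eqref{eq:LE} holds with $\sigma$ replaced by $\varphi(v^n)$.
\end{theorem}

The proof needs information on the stationary states of the infinite system.
For a local function $f$ and $\omega\in\Nb^{\Zd}$, let
\[
\G f(\omega):=\sum_{x,z\in\Zd}p(z)g(\omega_x)
\big(f(\omega-\one_x+\one_{x+z})-f(\omega)\big),\qquad\infty\pm1:=\infty.
\]
The series converges uniformly, so $\G f$ is continuous. We write $P[f]$ for
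$\int f\dd P$. A finite measure $P$ on $\Nb^{\Zd}$ is \emph{stationary} if
$P[\G f]=0$ for all local $f$.

\begin{theorem}[``Liouville'']\label{thm:liouville}
Assume \eqref{Ag} and \eqref{Ap}, and let $P$ be a stationary probability.

\noindent\textup{(a)} If $P$ is translation invariant and
$P(\omega_0=\infty)=0$, then $P=\int m_\lambda^{\otimes\Zd}\dd\beta(\lambda)$
for a probability $\beta$ on $\{\lambda\in[0,\gamma]:Z(\lambda)<\infty\}$.

\noindent\textup{(b)} In all cases, $P[g(\omega_0)]\le\gamma$.
\end{theorem}

Part (a) is of a classical type and underlies the one-block estimate of
\cite{GuPaVa88}. We prove it by the free energy argument of Holley
\cite{Hol71}. Part (b) is what controls the condensed mass.

\begin{proof}
(a) Define measures $P_x$ by $P_x[f]:=P[g(\omega_x)f(\omega-\one_x)]$. We
claim that they are all equal. Let $\Lambda\subset\Zd$ be a cube and
$P_\Lambda$ the marginal of $P$ on $\N^\Lambda$. For $\kk\in\N^\Lambda$ and
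$x\in\Lambda$, set
\[
W(\kk):=\prod_{y\in\Lambda}\frac1{g(\kk_y)!},\qquad
\varrho:=\frac{P_\Lambda}W,\qquad
b_x(\kk):=W(\kk)\varrho(\kk+\one_x),\qquad
q_x:=\sum_{y\notin\Lambda}p(y-x).
\]
Then $b_x$ is the marginal of $P_x$, and its mass is at most $g^*$. By bounded
convergence, $P[\G\Theta]=0$ for all bounded $\Theta:\N^\Lambda\to\R$. We
separate the jumps inside $\Lambda$ from the others and use the symmetry of
$p$ to get
\begin{multline}\label{eq:balance}
\frac12\sum_{x,y\in\Lambda}p(y-x)\sum_\kk(b_x(\kk)-b_y(\kk))
\big(\Theta(\kk+\one_x)-\Theta(\kk+\one_y)\big)\\
=\sum_{x\in\Lambda}q_x\sum_\kk\big(c_x(\kk)P_\Lambda(\kk)-b_x(\kk)\big)
\big(\Theta(\kk+\one_x)-\Theta(\kk)\big).
\end{multline}
Here $q_xc_x(\kk)$ is the conditional mean of
$\sum_{y\notin\Lambda}p(y-x)g(\omega_y)$ given $\omega|_\Lambda=\kk$, so that
$0\le c_x\le g^*$.

Take $\Theta=l_j(\varrho)$, where $l_j:=\max\{-j,\min\{j,\log\}\}$. For
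$s,s'\ge0$ and $0\le c\le g^*$,
\[
(cs-s')(l_j(s')-l_j(s))\le g^*s'+s.
\]
Indeed, the left-hand side is at most $cs\log(s'/s)$ if $s'\ge s$, and at most
$s'\log(s/s')$ if $s'<s$. With $s=\varrho(\kk)$ and $s'=\varrho(\kk+\one_x)$,
we see that the right-hand side of \eqref{eq:balance} is at most
$((g^*)^2+1)\sum_xq_x$. The terms on the left are nonnegative. Let
$j\to\infty$, and use $(s-s')(\log s-\log s')\ge(s-s')^2/(s+s')$ and the
Cauchy--Schwarz inequality:
\[
\sum_{x,y\in\Lambda}p(y-x)\|b_x-b_y\|_{\ell^1}^2\le C\sum_{x\in\Lambda}q_x
=o(\#\Lambda)\qquad\text{as}\quad\Lambda\uparrow\Zd.
\]
Let $f$ be local and $p(z)>0$. By translation invariance,
$|P_0[f]-P_z[f]|\le\|f\|_\infty\|b_x-b_{x+z}\|_{\ell^1}$ for
$(1-o(1))\#\Lambda$ sites $x$. Hence $P_0=P_z$, and the claim follows since
$\supp p$ generates $\Zd$.

By the claim, $\varrho(\kk)$ depends only on $\sum_x\kk_x$, so $P$ is
exchangeable. By de Finetti's theorem, the $\omega_x$ are independent with law
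$\mathfrak m$, given their empirical law $\mathfrak m$. Removing one particle
does not change $\mathfrak m$. We evaluate $P_0=P_z$, $z\ne0$, on the events
$\{\omega_0=k,\ \mathfrak m\in E\}$ and find that, almost surely,
\[
g(k+1)\mathfrak m(k+1)=\lambda\,\mathfrak m(k)\quad\text{for all }k\in\N,
\qquad\text{where}\quad\lambda:=\sum_lg(l)\mathfrak m(l).
\]
Thus $Z(\lambda)<\infty$ and $\mathfrak m=m_\lambda$.

(b) The stationary probabilities form a compact convex set that is invariant
under translations. Let $\lambda^*$ be the maximum of $P[g(\omega_0)]$ on this
set, and let $\mathcal S$ be the set of maximizers. Suppose that
$\lambda^*>\gamma$, and let $P\in\mathcal S$. Then
$\alpha:=P(\omega_0<\infty)>0$.

For $\chi_K:=(1-\omega_0/K)^+$ and local $f$ we have
$\G(\chi_Kf)=\chi_K\G f+O(1/K)$. Letting $K\to\infty$ shows that
$P(\,\cdot\mid\omega_0<\infty)$ is stationary. Therefore
$\lambda^*\le\alpha\lambda^*+(1-\alpha)\gamma$, and so $\alpha=1$. Next,
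\[
\G\min\{\omega_0,K\}=\one_{\omega_0<K}\sum_zp(z)g(\omega_z)
-\one_{\omega_0\le K}\,g(\omega_0).
\]
Integrating and letting $K\to\infty$, we get
$\lambda^*=\sum_zp(z)P[g(\omega_z)]$. Each $P[g(\omega_z)]$ is at most
$\lambda^*$, so the translate of $P$ by any $z\in\supp p$ lies in
$\mathcal S$. The compact convex set $\mathcal S$ is thus invariant under all
translations. Averaging over large cubes, we find a translation invariant
$P'\in\mathcal S$. As shown above, $P'(\omega_0=\infty)=0$. Now (a) and
\eqref{eq:moments} give $\lambda^*=\int\lambda\dd\beta\le\gamma$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
In Steps 1--4, $C$ depends only on $g$, $M$, and $T$.

\smallskip
\noindent\textsc{Step 1: Properties of the scheme.} Extend $\varphi$ by $0$ to
$(-\infty,0)$. Then \eqref{eq:scheme} is an ordinary differential equation in
$L^1(\Omega)$ with a Lipschitz right-hand side. We call its flow $S_n(t)$. For
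$\tau\theta_ng^*\le1$, the Euler map $v\mapsto v+\tau L_n[\varphi(v)]$
preserves order, constants, and the integral. It is therefore an $L^1$
contraction \cite{CrTa80}. Letting $\tau\to0^+$, we see that $S_n(t)$ is an
$L^1$ contraction which preserves order, mass, and bounds of the form
$0\le v\le K$. It also commutes with translations and maps grid functions to
grid functions.

Let $\Phi(r):=\int_0^r\varphi\in[0,\gamma r]$. Since
$\frac{\rm d}{{\rm d}t}\int\Phi(v^n)=-\En[\varphi(v^n)]$,
\begin{equation}\label{eq:energy}
\theta_n\sum_zp_n(z)
\big\|\varphi(v^n)(\cdot+\tfrac zn)-\varphi(v^n)\big\|_{L^2(Q_T)}^2
\le2\gamma M.
\end{equation}
By Jensen's inequality and \eqref{Ap}, it follows that
\begin{equation}\label{eq:slow}
\theta_n^{-1}\|\partial_tv^n\|_{L^2(Q_T)}\to0\quad\text{and}\quad
\big\|\varphi(v^n)(\cdot+\tfrac zn)-\varphi(v^n)\big\|_{L^2(Q_T)}\to0
\quad\text{for }z\in\supp p.
\end{equation}

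\smallskip
\noindent\textsc{Step 2: The resolvent energy of the difference.} For
$\veps\in(0,1]$, let
\[
\U:=\eta^n-v^n,\qquad\Z:=g(\eta^n)-\varphi(v^n),\qquad
h_\veps(t):=\E\big(\U(t),B_\veps^n[\U(t)]\big).
\]
We have $|\Z|\le g^*$ and $\|\Z(t)\|_{L^1}\le2g^*M$, so
$\|\Z(t)\|_{L^2}^2\le C$. By the symmetry of $p_n$, the drift of $\U$ is
$L_n[\Z]$. A jump from $x$ to $x+y$ changes $\U$ by $D=\one_{x+y}-\one_x$.
With $G:=B_\veps^n[\one_0]\ge0$,
\[
(D,B_\veps^n[D])=2n^{-d}(G(0)-G(y)),\qquad
\theta_n\sum_zp_n(z)\big(G(0)-G(\tfrac zn)\big)=1-\veps G(0)\le1.
\]
For fixed $n$ the total jump rate and $\|\U\|_{L^2}$ are bounded. Dynkin's
formula and the identity $L_nB_\veps^n=\veps B_\veps^n-I$ give
\[
h_\veps'\le\E\Big[-2(\U,\Z)+2\veps(B_\veps^n[\U],\Z)
+2\int_\Omega g(\eta^n)\dd x\Big].
\]
Since $\veps\|B_\veps^n[\U]\|_{L^2}^2\le(\U,B_\veps^n[\U])$, the middle term
is at most $(\U,B_\veps^n[\U])+\veps\|\Z\|_{L^2}^2$. Define
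\begin{align*}
F(k,r)&:=(k-r)(g(k)-\varphi(r))-g(k)
=(k-1)g(k)-k\varphi(r)-rg(k)+r\varphi(r),\\
I_n(t)&:=\E\int_0^t\!\!\int_\Omega F(\eta^n,v^n)\dd x\dd s.
\end{align*}
As $\U(0)=0$, we obtain
\begin{equation}\label{eq:gronwall}
h_\veps(t)+2I_n(t)\le\int_0^th_\veps(s)\dd s+C\veps.
\end{equation}
The function $F$ has no sign. However, \eqref{eq:moments} and Remark
\ref{rem:basic} (a) show that, when $R(\lambda)<\infty$,
\begin{equation}\label{eq:sign}
\sum_kF(k,r)m_\lambda(k)=(R(\lambda)-r)(\lambda-\varphi(r))
\ge\frac1{g^*}|\lambda-\varphi(r)|^2.
\end{equation}

\smallskip
\noindent\textsc{Step 3: Averaged laws are stationary in the limit.} Fix
$t\le T$. Let $w:[0,\infty)\to[0,\infty)$ be Lipschitz, and let $O$ be
$\Omega$, a cube, or the complement of a cube. Assume that $O$ is bounded or
that $w$ vanishes on some interval $[0,r_*]$ with $r_*>0$. Put
$a_n:=w(v^n)\one_O$, and define a measure on $\Nb^{\Zd}$ by
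\[
P_n^{w,O}[f]:=\int_0^t\!\!\int_\Omega a_n(x,s)\,\E f(\tau_x\eta_s^n)
\dd x\dd s.
\]
The norms $\|a_n(s)\|_{L^1}$ are bounded, so these measures have weak limit
points. We claim:
\begin{enumerate}
\item[(i)] every limit point $P$ is stationary;
\item[(ii)] if $w$ is constant on $[K,\infty)$ for some $K<\rho_c$, then
$P=\int m_\lambda^{\otimes\Zd}\dd\beta(\lambda)$ for a finite measure $\beta$
with $\int R\dd\beta<\infty$.
\end{enumerate}

Let $f$ be local. Since $p_n\to p$ in $\ell^1$,
\[
\theta_n^{-1}\partial_s\E f(\tau_x\eta_s^n)=\E\,\G f(\tau_x\eta_s^n)+o(1)
\qquad\text{uniformly in }(x,s).
\]
On the torus the error also contains the jumps with $|z|\ge n/2$, whose
probability tends to zero. Multiply by $a_n$ and integrate by parts in $s$.
The boundary terms are $O(\theta_n^{-1})$. Moreover,
$|\partial_sa_n|\le\operatorname{Lip}(w)|\partial_sv^n|$, and $\partial_sa_n$
vanishes outside a set of bounded measure, namely $O\times(0,T)$ or
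$\{v^n\ge r_*\}$. By \eqref{eq:slow} and the Cauchy--Schwarz inequality,
$\theta_n^{-1}\|\partial_sa_n\|_{L^1(Q_T)}\to0$. This proves (i).

In case (ii), $w$ is bounded, and
$w(r)=w\big(R(\min\{\varphi(r),\varphi(K)\})\big)$ is a Lipschitz function of
$\varphi(r)$, because $\varphi(K)<\gamma$. In the same way, \eqref{eq:slow}
gives $\|a_n(\cdot+\frac zn)-a_n\|_{L^1(Q_T)}\to0$ for $z\in\supp p$. Hence
$P$ is translation invariant. By lower semicontinuity,
$P[\omega_0]\le\|w\|_\infty MT$. Theorem \ref{thm:liouville} (a) now
gives (ii).

\smallskip
\noindent\textsc{Step 4: A lower bound for $I_n$.} Let $\delta\in(0,1)$, and
choose $K\in(0,\rho_c)$ with $\varphi(K)\ge\gamma-\delta$. From the second
formula for $F$, and since $g(k)\le g^*k$,
\begin{align*}
F(k,r)&\ge F(k,r')-2g^*k(r-r')&&\text{for }r\ge r'\ge0,\\
F(k,r)&\ge F(k,K)+(r-K)(\gamma-g(k))-\delta(k+r)&&\text{for }r\ge K.
\end{align*}
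Choose a Lipschitz partition of unity $w_0,\dots,w_J$ on $[0,\infty)$ and
points $r_0=0$, $r_1,\dots,r_J\in[0,K]$ with these properties: $w_0=1$ near
$0$, each $w_j$ is constant on $[K,\infty)$, and
$0\le\min\{r,K\}-r_j\le\delta$ when $w_j(r)>0$. Hat functions on a fine grid
of $[0,K]$ will do, once the first two are added together. Then
\begin{equation}\label{eq:split}
F(k,r)\ge\sum_{j=0}^Jw_j(r)F_j(k)+(r-K)^+(\gamma-g(k))-C\delta(k+r),
\end{equation}
where $F_j(k):=F(k,r_j)+\delta k$.

Fix a cube $O$ and insert \eqref{eq:split} into $I_n(t)$. Since $F_0\ge0$, we
may drop the term $j=0$ outside $O$. With $w_*(r):=(r-K)^+$,
\[
I_n(t)\ge\sum_{j=0}^JP_n^{w_j,O}[F_j(\omega_0)]
+\sum_{j=1}^JP_n^{w_j,\Omega\setminus O}[F_j(\omega_0)]
+P_n^{w_*,\Omega}[\gamma-g(\omega_0)]-C\delta.
\]
Every subsequence has a further subsequence along which all these measures
converge. The term with $w_*$ then has a nonnegative limit, by (i) and Theorem
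\ref{thm:liouville} (b). Since $g(k)\to\gamma\ge\varphi(r_j)$, we have
$F_j(k)\to\infty$ as $k\to\infty$. With $F_j(\infty):=\infty$, the function
$F_j$ is thus lower semicontinuous and bounded below on $\Nb$. By (ii) and
\eqref{eq:sign}, along this subsequence,
\begin{equation}\label{eq:lower}
\liminf I_n(t)\ge\frac1{g^*}\sum_{j=0}^J\int|\lambda-\varphi(r_j)|^2
\dd\beta_j(\lambda)-C\delta.
\end{equation}
Here $\beta_j$ represents the limit of $P_n^{w_j,O}$, and the masses of the
$\beta_j$ add up to $t|O|$.

As $\delta$ and the first subsequence are arbitrary,
$\liminf_nI_n(t)\ge0$ for every $t$. Since $F(k,r)\ge-g^*(k+r)$, the function
$I_n(t)+2g^*Mt$ is nondecreasing. Using a fine grid of times, we conclude that
\begin{equation}\label{eq:uniform}
\liminf_{n\to\infty}\ \inf_{t\le T}I_n(t)\ge0.
\end{equation}

\smallskip
\noindent\textsc{Step 5: The limit $\veps\to0^+$ and local equilibrium.} By
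\eqref{eq:gronwall}, \eqref{eq:uniform}, and Gr\"onwall's inequality,
\[
\limsup_{n\to\infty}\ \sup_{t\le T}h_\veps(t)\le C\veps
\qquad\text{and}\qquad\limsup_{n\to\infty}I_n(T)\le C\veps.
\]
Since $h_1\le h_\veps$, letting $\veps\to0^+$ gives \eqref{eq:comp}. It also
gives $I_n(T)\to0$.

Let $f$ be local, and let $f_\ell$ be the average of its translates over
$\{1,\dots,\ell\}^d$. Under $m_\lambda^{\otimes\Zd}$, the function $f_\ell$
has mean $\bar f(\lambda)$ and variance $O(\ell^{-d})$, uniformly in
$\lambda$. Let $\varpi$ be a concave modulus of continuity of $\bar f$, and
allow $C$ to depend also on $f$ and $O$. Set
\[
X_\ell:=\limsup_{n\to\infty}\E\int_0^T\!\!\int_O
\big|f_\ell(\tau_x\eta^n_t)-\bar f(\varphi(v^n))\big|\dd x\dd t.
\]
Apply Step 4 with $t=T$, starting from a subsequence that realizes $X_\ell$.
By \eqref{eq:lower}, $\sum_j\int|\lambda-\varphi(r_j)|^2\dd\beta_j\le
C\delta$. Also $|\varphi(r)-\varphi(r_j)|\le C\delta$ when $w_j(r)>0$. By
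Jensen's inequality,
\[
X_\ell\le\sum_j\int m_\lambda^{\otimes\Zd}
\big[|f_\ell-\bar f(\varphi(r_j))|\big]\dd\beta_j(\lambda)+C\varpi(C\delta)
\le C\ell^{-d/2}+C\varpi(C\sqrt\delta).
\]
Hence $X_\ell\le C\ell^{-d/2}$. Finally, take $O$ so large that
$\overline O\times[0,T]$ contains the support of the function $\psi$ in
\eqref{eq:LE}. Since $\psi$ is uniformly continuous, replacing
$f(\tau_x\eta^n_t)$ by $f_\ell(\tau_x\eta^n_t)$ changes the integral by $o(1)$
as $n\to\infty$. We conclude by letting $\ell\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Reduction to a deterministic statement}

Let $v^n(t):=S_n(t)\eta_0^n$ and $\psi\in C_{\rm c}^\infty(\Omega)$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:dual}
|(f,\psi)|^2\le(f,B_1^n[f])\big(\|\psi\|_{L^2}^2+\En[\psi]\big)
\le C_\psi\,(f,B_1^n[f])\qquad\text{for }f\in L^2(\Omega).
\end{equation}
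So \eqref{eq:comp} gives $\E|(\eta_t^n-v^n(t),\psi)|^2\to0$ for every $t$. By
Remark \ref{rem:basic} (b), $t\mapsto(v^n(t),\psi)$ is Lipschitz, uniformly in
$n$. Likewise, $(\eta_t^n,\psi)$ is the sum of a uniformly Lipschitz process
and a martingale of variance at most $2g^*Tn^{-d}\En[\psi]$. Doob's inequality
and a fine grid of times make the convergence uniform in $t$.

In view of Theorem \ref{thm:comp} and the continuity of $\bar f$, it remains
to prove in each case that
\begin{equation}\label{eq:goal}
v^n(t)\to\mu_t\ \text{ in }\mathcal D'(\Omega)\text{ for all }t\in[0,T],
\qquad\varphi(v^n)\to\sigma\ \text{ in }L^1_{\rm loc}(\Omega\times[0,T]).
\end{equation}

\subsection{Stability and convergence of the scheme}\label{sec:scheme}

Let $v,\tilde v$ be nonnegative solutions of \eqref{eq:scheme} in
$L^1\cap L^\infty$, and put $\U:=v-\tilde v$ and
$\Z:=\varphi(v)-\varphi(\tilde v)$. Since $\U\Z\ge\Z^2/g^*$,
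\[
\frac{\rm d}{{\rm d}t}(\U,B_1^n[\U])=-2(\U,\Z)+2(B_1^n[\U],\Z)
\le-\frac1{g^*}\|\Z\|_{L^2}^2+g^*(\U,B_1^n[\U]).
\]
Therefore
\begin{equation}\label{eq:stab}
(\U(t),B_1^n[\U(t)])+\frac1{g^*}\int_0^t\|\Z\|_{L^2}^2\dd s
\le e^{g^*t}\,(\U(0),B_1^n[\U(0)]).
\end{equation}
For two bounded solutions of \eqref{eq:PDE}, the Fourier transforms satisfy
$\partial_t\widehat\U=-\widehat\Op\,\widehat\Z$. By Plancherel's theorem,
\eqref{eq:stab} then holds with $(I-\Op)^{-1}$ in place of $B_1^n$. In
particular, bounded solutions are unique.

We now use the usual compactness argument for monotone schemes
(cf.~\cite{DTEnJa19}). Let $0\le u_0\in L^1\cap L^\infty$, and let $\Pi_nu_0$
denote its cell averages, so that $\Pi_nu_0\to u_0$ in $L^1$. The functions
$S_n(t)\Pi_nu_0$ are bounded in $L^1\cap L^\infty$. By $L^1$ contraction they
have a common $L^1$ modulus of continuity in $x$, and they are equicontinuous
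in $t$ with values in $\mathcal D'$. By the theorems of Kolmogorov and
Arzel\`a--Ascoli, they are precompact in $C([0,T];L^1_{\rm loc})$. By Remark
\ref{rem:basic} (b), every limit point solves \eqref{eq:PDE}--\eqref{eq:IC}.
Thus the solution $u$ exists, and
\begin{equation}\label{eq:conv}
S_n(\cdot)\Pi_nu_0\to u\qquad\text{in}\quad C([0,T];L^1_{\rm loc}(\Omega)).
\end{equation}
The $L^1$ contraction passes to the limit. So the solution is well defined for
all $0\le u_0\in L^1$, and it depends contractively on $u_0$.

For a grid function $f$, let $\widehat f(\xi):=n^{-d}\sum_{x\in\Omega_n}
f(x)e^{-ix\cdot\xi}$. Then
\begin{equation}\label{eq:parseval}
(f,B_1^n[f])=\int_{[-\pi n,\pi n)^d}
\frac{|\widehat f(\xi)|^2}{1+\widehat L_n(\xi)}\dd\xi,
\end{equation}
where $\dd\xi$ is Lebesgue measure divided by $(2\pi)^d$ if $\Omega=\R^d$, and
counting measure on $2\pi\Zd$ if $\Omega$ is the torus.

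\subsection{Integrable profiles}\label{sec:a}

Let $\eta_0^n\to u_0$ weakly in $L^1$. By the Dunford--Pettis theorem,
$\delta_K:=\sup_n\|(\eta_0^n-K)^+\|_{L^1}\to0$ as $K\to\infty$. Moreover,
every subsequence has a further subsequence along which
$\min\{\eta_0^n,K\}$ has a weak $L^1$ limit $u_0^K$ for each $K\in\N$. Clearly
$0\le u_0^K\le K$ and $\|u_0-u_0^K\|_{L^1}\le\delta_K$. Let $u^K$ be the
solution with datum $u_0^K$.

The functions $f_n:=\min\{\eta_0^n,K\}-\Pi_nu_0^K$ are bounded in
$L^1\cap L^2$, and $\widehat f_n\to0$ pointwise and boundedly. We split
\eqref{eq:parseval} at $|\xi|=\rho\ge1$ and use \eqref{AL} to get
$\limsup_n(f_n,B_1^n[f_n])\le C_K\rho^{-s}$. Hence $(f_n,B_1^n[f_n])\to0$. By
\eqref{eq:stab}, \eqref{eq:dual}, and \eqref{eq:conv}, the solutions
$S_n(t)\min\{\eta_0^n,K\}$ converge to $(u^K\dd x,\varphi(u^K))$ in the sense
of \eqref{eq:goal}.

By $L^1$ contraction these solutions are within $\delta_K$ of $v^n(t)$ in
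$L^1$, and $u^K(t)$ is within $\delta_K$ of $u(t)$. Since $\varphi$ is
Lipschitz, letting $K\to\infty$ gives \eqref{eq:goal} with limit
$(u\dd x,\varphi(u))$. The limit does not depend on the subsequence, so part
(a) follows.

\subsection{Frozen condensates}

Let $\bar v^n(t):=S_n(t)\bar\eta^n$, whose limit was found in Section
\ref{sec:a}. Put $\U:=v^n-\bar v^n$ and
$\Z:=\varphi(v^n)-\varphi(\bar v^n)$. Then
\[
\U\ge0,\qquad\U(0)=\zeta^n,\qquad\|\U(t)\|_{L^1}=\|\zeta^n\|_{L^1},\qquad
0\le\Z\le\min\{\gamma,g^*\U\}.
\]
Choose $q_n\ge0$ with $B_1^n[q_n]\ge1$ on $\supp\zeta^n$ and
$\kappa_n:=\|q_n\|_{L^1}\to0$. Let $e_n:=\min\{1,B_1^n[q_n]\}$. As a minimum
of two supersolutions, it satisfies $e_n-L_n[e_n]\ge0$. Since
$\int L_n[e_n]\dd x=0$, it follows that
\[
\|e_n\|_{L^1}\le\kappa_n,\qquad\|L_n[e_n]\|_{L^1}\le2\kappa_n,\qquad
\En[e_n]\le2\kappa_n.
\]
For $\psi\in C_{\rm c}^\infty(\Omega)$ or $\psi\equiv1$, the discrete product
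rule gives
\[
\|L_n[e_n\psi]\|_{L^1}\le2\kappa_n\|\psi\|_{L^\infty}
+\kappa_n\|L_n[\psi]\|_{L^\infty}+2\big(\En[e_n]\,\En[\psi]\big)^{1/2}\to0.
\]
Now $\frac{\rm d}{{\rm d}t}(\U,e_n\psi)=(\Z,L_n[e_n\psi])$ and
$e_n\zeta^n=\zeta^n$. Hence $(\U(t),e_n\psi)-(\zeta^n,\psi)\to0$, uniformly in
$t$. The choice $\psi\equiv1$ shows that $\|(1-e_n)\U(t)\|_{L^1}\to0$, and
then the other choices show that $\U(t)\to\zeta$ in $\mathcal D'$. Finally,
$0\le\Z\le\gamma e_n+g^*(1-e_n)\U\to0$ in $L^1(Q_T)$. This proves
\eqref{eq:goal} in case (b).

\subsection{Measure data in one dimension}

Here $\Op=a\partial_x^2$ with $a=\frac12\sum_zz^2p(z)$, and $\widehat
L_n(\xi)\ge c\xi^2$ on $[-\pi n,\pi n]$. Conditions of the type
\eqref{eq:graph} go back to Brezis \cite{Bre72}. If $(\mu,\sigma)$ and
$(\tilde\mu,\tilde\sigma)$ are measure solutions, then
$\sigma,\tilde\sigma\le\gamma$, and for a.e.\ $t$,
\[
\int(\sigma-\tilde\sigma)\dd(\mu_t-\tilde\mu_t)
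=(\sigma-\tilde\sigma,\mu_t^{\rm ac}-\tilde\mu_t^{\rm ac})
+\int(\gamma-\tilde\sigma)\dd\mu_t^{\rm s}
+\int(\gamma-\sigma)\dd\tilde\mu_t^{\rm s}
\ge\frac{\|\sigma-\tilde\sigma\|_{L^2}^2}{g^*}.
\]
So \eqref{eq:stab} holds for measure solutions, with $(I-\Op)^{-1}$ and the
duality of $H^{-1}$ and $H^1$. This gives uniqueness.

Let $u_0^j$ be mollifications of $\mu_0$, and let $u^j$ be the corresponding
bounded solutions. Finite measures belong to $H^{-1}$ in one dimension, so
$u_0^j\to\mu_0$ in $H^{-1}$. By the continuous version of \eqref{eq:stab},
there are $\mu$ and $\sigma$ such that
\[
u^j\to\mu\quad\text{in }C([0,T];H^{-1}),\qquad
\varphi(u^j)\to\sigma\quad\text{in }L^2(Q_T).
\]
The $\mu_t$ are nonnegative measures of mass at most $\mu_0(\Omega)$, we have
$0\le\sigma\le\gamma$, and $\partial_t\mu=a\partial_x^2\sigma$. The bound
\eqref{eq:energy} on difference quotients applies to $S_n(t)\Pi_nu_0^j$.
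Together with \eqref{eq:conv}, it shows that $\varphi(u^j)$ is bounded in
$L^2(0,T;H^1)$. Hence $\varphi(u^j)\to\sigma$ weakly in this space.

We may therefore pass to the limit in
$(\varphi(u^j)-\varphi(k))(u^j-k)\ge0$ in $\mathcal D'(Q_T)$. For a.e.\ $t$
and all rational $k\ge0$, we find that
\[
(\sigma(t)-\varphi(k))(\mu_t-k\dd x)\ge0\qquad\text{as a measure.}
\]
The absolutely continuous part gives $\sigma(t)=\varphi(\mu_t^{\rm ac})$ a.e.
The singular part gives $\sigma(t)\ge\sup\varphi=\gamma$ at
$\mu_t^{\rm s}$-a.e.\ point. Thus $(\mu,\sigma)$ is a measure solution.

Finally, let $f_n^j:=\eta_0^n-\Pi_nu_0^j$. By \eqref{eq:parseval} and
dominated convergence,
\[
\lim_{n\to\infty}(f_n^j,B_1^n[f_n^j])
=\int\frac{|\widehat\mu_0(\xi)-\widehat u_0^j(\xi)|^2}{1+a\xi^2}\dd\xi,
\]
and the right-hand side tends to zero as $j\to\infty$. Apply \eqref{eq:stab}
to $v^n$ and $S_n(\cdot)\Pi_nu_0^j$, and use \eqref{eq:dual} and
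\eqref{eq:conv}. Letting first $n\to\infty$ and then $j\to\infty$, we obtain
\eqref{eq:goal}. This proves part (c) and completes the proof of Theorem
\ref{thm:main}. \qed

\end{document}
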